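\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\vep}{\varepsilon}
\newcommand{\dd}{\mathsf d}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Uniform regularity and the vanishing entropy limit\\ in dynamic optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider optimal transport with an entropy cost of weight $\vep$ along the curve, between arbitrary probability measures on the flat torus of any dimension. We prove that, locally in time, the potential $u^\vep$ is bounded in $C^{1,\alpha}$ and $\vep\log m^\vep$ is bounded in $C^{0,\alpha}$. The constants depend neither on $\vep$ nor on the marginals. As $\vep\to0$, the potentials converge in $C^1$ to a solution of an Aronsson equation, whose boundary values are Kantorovich potentials on the supports of the marginals and are infinite elsewhere. The densities obey a pointwise large deviation law. The convergence holds along subsequences in general, and for the whole family when Kantorovich potentials are unique. The main tool is a maximum principle for finite differences, which replaces the missing ellipticity by an iteration on quadratic forms.
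\end{abstract}

\tableofcontents

\section{Introduction}

This article concerns the passage from entropy-penalized transport to classical optimal transport. Given probability measures $m_0,m_1$ on the torus $\T^d=\R^d/\mathbb Z^d$, consider the problem
\begin{equation}\label{func}
\min\ \cB_\vep(m,v):=\int_0^1\!\!\int_{\T^d}\frac{|v|^2}2\,dm\,dt+\vep\int_0^1\!\!\int_{\T^d}m\log m\,dx\,dt,
\qquad
\begin{cases}m_t+\dive(mv)=0,\\ m(0)=m_0,\ m(1)=m_1.\end{cases}
\end{equation}
For $\vep=0$ this is the Benamou--Brenier formula \cite{BB} for $\frac12W_2^2(m_0,m_1)$. For $\vep>0$ the optimal velocity is $v=Du$, where $(u,m)$ solves the mean field planning system
\begin{equation}\label{sys}
u_t+\tfrac12|Du|^2=\vep\log m,\qquad m_t+\dive(mDu)=0\qquad\text{in }Q:=(0,1)\times\T^d .
\end{equation}
As observed by P.-L. Lions \cite{L}, the density can be eliminated, which leaves the elliptic equation
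\begin{equation}\label{E}
u_{tt}+2Du\cdot Du_t+D^2u\,Du\cdot Du+\vep\Delta u=0 .
\end{equation}

Porretta \cite{P} developed this point of view, proved that the minimizer is smooth when the marginals are positive and Lipschitz, and interpreted \eqref{E} as a vanishing viscosity approximation of optimal transport. (Our $u$ has the opposite sign to his.) His Lipschitz bound depends on $\vep$ and on $\log m_0,\log m_1$. In \cite[Section 6.3]{P} he asks what happens when positivity is dropped and the entropy vanishes, and whether the estimates can be localized in time. He proves there a one-sided bound of the form $c|Du|^2+\vep\log m\le K_t$. It does not control $\cD u:=(u_t,Du)$ where the density is exponentially small, and this is where the difficulty lies: \eqref{E} loses its ellipticity both as $\vep\to0$ and as the gradient grows.

We answer these questions for the model problem \eqref{func}. The first result is an estimate that is uniform in all the data.

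\begin{theorem}\label{T1}
There is $\alpha=\alpha(d)\in(0,1)$ with the following property. Let $m_0,m_1\in\cP(\T^d)$ and $0<\vep\le1$. Problem \eqref{func} has a unique minimizer $(m^\vep,Du^\vep)$, and $(u^\vep,m^\vep)$ is a smooth solution of \eqref{sys}. Normalize $u^\vep$ by $\int u^\vep(\frac12,x)\,dx=0$. Then, for every $a\in(0,\frac12)$,
\begin{equation}\label{mainest}
\|u^\vep\|_{C^{1,\alpha}([a,1-a]\times\T^d)}+\|\vep\log m^\vep\|_{C^{0,\alpha}([a,1-a]\times\T^d)}\le C(d,a).
\end{equation}
\end{theorem}

The second result identifies the limit. Let $\dd$ be the distance on $\T^d$. A \emph{Kantorovich pair} consists of real functions $\varphi_0$ on $\supp m_0$ and $\varphi_1$ on $\supp m_1$ such that $\varphi_1(y)-\varphi_0(x)\le\frac12\dd(x,y)^2$, with equality on the support of every optimal plan. A \emph{transport ray} is a minimizing geodesic $\gamma:[0,1]\to\T^d$ with $(\gamma(0),\gamma(1))$ in the support of an optimal plan.

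\begin{theorem}\label{T2}
Let $m_0,m_1\in\cP(\T^d)$. Every sequence $\vep\to0$ has a subsequence along which $u^\vep\to u$ in $C^1_{\rm loc}(Q)$. Every such limit belongs to $C^{1,\alpha}_{\rm loc}(Q)$ and has the following properties.
\begin{itemize}
\item[(i)] It is a viscosity solution of \eqref{E} with $\vep=0$. The function $I:=-u_t-\frac12|Du|^2$ is nonnegative, and along the subsequence
\[
m^\vep=\exp\Big(-\frac{I+o(1)}{\vep}\Big)\qquad\text{locally uniformly in }Q.
\]
\item[(ii)] It is nonincreasing in $t$. The limits $u(0^+,\cdot)$ and $u(1^-,\cdot)$ form a Kantorovich pair on the supports of the marginals, while $u(0^+,\cdot)=+\infty$ outside $\supp m_0$ and $u(1^-,\cdot)=-\infty$ outside $\supp m_1$.
\item[(iii)] Along every transport ray, $I(t,\gamma(t))=0$ and $Du(t,\gamma(t))=\dot\gamma(t)$ for $0<t<1$.
\end{itemize}
Suppose moreover that the Kantorovich pair is unique up to an additive constant, as happens when one of the two supports is connected by rectifiable arcs. Then there is exactly one normalized continuous viscosity solution satisfying {\rm(ii)}, and the whole family $u^\vep$ converges to it.
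\end{theorem}

Thus the entropy selects a $C^{1,\alpha}$ extension of the Kantorovich potentials to the whole cylinder. The amount by which this extension fails to solve the Hamilton--Jacobi equation is the exponential decay rate of the density. Both theorems rest on a local estimate.

\begin{theorem}\label{T3}
Let $0<\vep\le1$, and let $u$ be a smooth solution of \eqref{E} in an open set $\mathcal O\subset\R^{1+d}$, with $|u|\le K$. For every $\mathcal O'\Subset\mathcal O$ we have $\|u\|_{C^{1,\alpha}(\mathcal O')}\le C$, where $\alpha=\alpha(d)$ and $C=C(d,K,\mathcal O',\mathcal O)$.
\end{theorem}

We now compare these statements with earlier work. Smooth solutions with positive data were studied in \cite{L,Mu,P}. Bocchi and Porretta \cite{BP} treated compact manifolds, and proved an $L^1\to L^\infty$ regularizing effect and the convergence of the curves $m^\vep$ to Wasserstein geodesics. In dimension one, for fixed $\vep$, Cardaliaguet, Munoz and Porretta \cite{CMP} proved positivity and smoothness for continuous marginals that may vanish. The point of Theorem \ref{T1} is the uniformity in $\vep$. Convergence of potentials and large deviations are known for the Schr\"odinger problem \cite{NW,BGN}, which is a different regularization.

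The uniformity is tied to the regularity problem for the infinity Laplacian. Time-independent solutions of \eqref{E} solve $\Delta_\infty u+\vep\Delta u=0$, the approximation used by Evans and Smart \cite{EvSm} to prove everywhere differentiability. Equation \eqref{E} with $\vep=0$ is the anisotropic blow-up of $\Delta_\infty u=0$ found by Evans and Savin \cite{EvSa}. Planar regularity is due to \cite{Sa,EvSa,X}. In dimension $d\ge3$, the $C^{1,\alpha}$ estimate for infinity harmonic functions was obtained in the recent preprint \cite{O}, which is the closest result to Theorem \ref{T3}; see also \cite{MWZ} for $p$-harmonic functions with large $p$. The proof in \cite{O} goes through a Liouville theorem for entire solutions of \eqref{E} with $\vep=0$ that have affine approximations at all centers and scales. Theorem \ref{T3} gives another proof of the estimate of \cite{O}. It goes further in that it is uniform in $\vep$ and applies to all bounded local solutions of the time-dependent equation. We do not use the results of \cite{O}.

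Our main step is a bound for $Du$. We start as in the method of Ishii and Lions \cite{IL}, which produces a maximum point of a finite difference against a test function that is slightly concave in one direction. For a uniformly elliptic equation this is already a contradiction. Here we argue as follows. The almost maximum points must avoid a cone, so they can be touched by an exterior ball. A barrier at the touching point, in the spirit of Hopf and Bony \cite{Bo}, shows that the test function can be flattened in the normal direction. Each flattening divides a determinant by a large factor, and this cannot go on for long. A related use of shifts in a degenerate comparison argument appears in \cite{BaBu}.

Section \ref{S2} fixes the notation. Section \ref{S3} contains the argument just described, and Section \ref{S4} deduces Theorem \ref{T3}. Theorems \ref{T1} and \ref{T2} are proved in Sections \ref{S5} and \ref{S6}. A blow-up lemma is left to the Appendix.

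\section{Notations and preliminary facts}\label{S2}

We write $\cD=(\partial_t,D)$, $z=(z_1,z')\in\R\times\R^{d-1}$ and $Q_r=(-r,r)\times B_r$. For a symmetric matrix $M$ we set $M[\xi]=M\xi\cdot\xi$, so that \eqref{E} reads
\[
\cD^2u[(1,Du)]+\vep\Delta u=0 .
\]
The equation is invariant under rotations in $x$ and under $u\mapsto-u(-t,x)$. Moreover, if $\ell$ is affine in $(t,x)$ with $D\ell=p$, and $\tau,\lambda>0$, then
\begin{equation}\label{inv}
\tilde u(t,x)=\frac{\tau}{\lambda^2}\,(u-\ell)(t_0+\tau t,\ x_0+\tau tp+\lambda x)
\end{equation}
solves \eqref{E} with $\vep\tau^2/\lambda^2$ in place of $\vep$. Unless stated otherwise, constants depend only on $d$.

We use the following existence result; see \cite[Theorem 1.1 and Section 6.3]{P} and \cite{BP}.

\begin{theorem}\label{exist}
If $m_0,m_1$ are smooth positive probability densities on $\T^d$, then \eqref{sys} has a solution with $u\in C^2(Q)\cap C^1(\overline Q)$, $m\in C(\overline Q)$, $m>0$, $m(0)=m_0$ and $m(1)=m_1$. The pair $(m,Du)$ minimizes \eqref{func}.
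\end{theorem}

By Schauder theory, these solutions are smooth in $Q$.

Given two $C^2$ solutions $u_1,u_2$ of \eqref{E} with the same $\vep\ge0$, we always write
\[
w(t,x,z)=u_1(t,x+z)-u_2(t,x).
\]
Two properties of $w$ will be used. The first is the identity
\begin{equation}\label{exch}
w(t,x,z)+w(t,x_*,z_*)=w(t,x_*,x+z-x_*)+w(t,x,x_*+z_*-x).
\end{equation}
The second comes from the equation.

\begin{lemma}\label{two}
At an interior local maximum of $w(t,x,z)-\phi(z)-\psi(t,x)$, with $\phi,\psi\in C^2$, we have
\begin{equation}\label{twop}
D^2\phi[D\psi]+\cD^2\psi[(1,D\phi-D\psi)]+\vep\Delta\psi\ \ge\ 4\vep\max(-\phi_{z_1z_1},0).
\end{equation}
\end{lemma}

\begin{proof}
Use the variables $(t,x,y)$ with $y=x+z$. At the maximum, $Du_1=D\phi$ and $Du_2=D\phi-D\psi$, and all second directional derivatives are nonpositive. Add the one in the direction $(1,Du_2,Du_1)$ to $\vep$ times those in the directions $(0,e_i,e_i)$. The terms in $u_1,u_2$ vanish by \eqref{E}, so the left side of \eqref{twop} is nonnegative. Replacing $(0,e_1,e_1)$ by $(0,e_1,-e_1)$ adds the term $4\vep\phi_{z_1z_1}$.
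\end{proof}

\section{A maximum principle for finite differences}\label{S3}

The following configuration is what one sees after rescaling at a maximum point in the Ishii--Lions method.

\begin{definition}
Let $G$ be a positive definite symmetric matrix of size $d-1$, let $R\ge1$, and set $A(z)=G[z']-z_1^2$. A \emph{$(G,R)$-saddle} is a pair of $C^2$ solutions of \eqref{E}, with the same $\vep\ge0$, defined near $[-R,R]\times\overline B_2$, such that
\begin{equation}\label{saddle}
w(0,0,0)=0,\qquad w(t,x,z)\le A(z)+R^{-4}\quad\text{for }|t|\le R,\ |x|\le1,\ |z|\le1 .
\end{equation}
For $d=1$ it is understood that $A(z)=-z^2$.
\end{definition}

\begin{theorem}\label{nosaddle}
If a $(\Lambda_0\,{\rm Id},R)$-saddle exists with $\Lambda_0\ge1$, then $\log R\le C\Lambda_0^{1/3}$.
\end{theorem}

What matters later is that the exponent is less than $\frac12$. We obtain the theorem by iterating the next statement. Fix
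\[
\theta=5^{-d}\,12^{-4d}.
\]

\begin{proposition}\label{step}
There is $M=M(d)$ with the following property. Suppose that a $(G,R)$-saddle exists, where $\theta\,{\rm Id}\le G\le\Lambda\,{\rm Id}$, $\Lambda\ge1/\theta$ and $R\ge\Lambda^M$. Then $d\ge2$, and there is a $(\hat G,R^{1/12})$-saddle with
\[
\hat G\ge\theta\,{\rm Id},\qquad \det\hat G\le12^{-4d}\det G .
\]
\end{proposition}

\begin{proof}
We use two small parameters $\beta,\delta$, which depend only on $d$ and are fixed in Step 4. Constants $C$ may depend on them. Since $\Lambda\ge2$, every constant is at most $\Lambda^C$. The exponent $M$ is chosen last, so each quantity of the form $\Lambda^CR^{-c}$ with $c>0$ is as small as we wish.

\medskip\noindent
Step 1 (\emph{the contact persists in time}). The function
\[
w-A(z)-2R^{-4}\big(|z|^2+|x|^2+t^2/R^2\big)
\]
vanishes at the origin and is negative on the boundary of the set in \eqref{saddle}. At an interior maximum we apply \eqref{twop}, with $\phi_{z_1z_1}\le-1$. This gives $4\vep\le\Lambda^CR^{-4}+C\vep R^{-4}$, and hence
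\begin{equation}\label{epssmall}
\vep\le\Lambda^CR^{-4}.
\end{equation}

We claim that for each $|t_1|\le R$ there are $x_*,z_*$ with
\begin{equation}\label{line}
|x_*|+|z_*|\le6R^{-1/2},\qquad w(t_1,x_*,z_*)\ge-6R^{-4}.
\end{equation}
Suppose $t_1>0$; the case $t_1<0$ is symmetric. Maximize $w-\phi-\psi$ over $-R\le t\le t_1$ and $|x|,|z|\le1$, with
\[
\phi=A(z)+|z|^2,\qquad \psi=R^{-3}|x|^2-2R^{-6}(t+R)^2 .
\]
The value at the origin is $2R^{-4}$. By \eqref{saddle}, a maximum point therefore has $t>-R$ and $|z|^2+R^{-3}|x|^2\le7R^{-4}$. If $t<t_1$, the point is interior, and by \eqref{epssmall} the left side of \eqref{twop} is at most $-4R^{-6}+\Lambda^CR^{-7}<0$. This is impossible, so $t=t_1$. Since $\phi\ge0$ and $\psi\ge-8R^{-4}$, the claim follows.

\medskip\noindent
Step 2 (\emph{almost contact points avoid a cone}). Suppose that
\begin{equation}\label{almost}
|t|\le R,\qquad|x|\le\tfrac12,\qquad|z|\le R^{-1/4},\qquad w(t,x,z)\ge-R^{-1/4}.
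\end{equation}
Apply \eqref{exch} with the point given by \eqref{line} at time $t$, and bound the right side by \eqref{saddle}. We get $A(x)\ge-C\Lambda R^{-1/4}$. With $\rho:=\Lambda^{-7}$, this implies
\begin{equation}\label{cone}
x_1\le|G^{1/2}x'|+\rho/2 .
\end{equation}

Let $S={\rm diag}(1,G^{1/2})$. In Steps 2 and 3, $\dist$ refers to the norm $\|x\|=|S^{-1}x|$. Consider the closed convex set
\[
\cK=\{g\le0\},\qquad g(x)=\rho+2|G^{1/2}x'|-x_1 .
\]
The function $g$ is $3\Lambda$-Lipschitz for this norm. Under \eqref{cone} we have $g(x)\ge\max(\rho/2,|G^{1/2}x'|,|x_1|)$, and so $|x|\le2\Lambda g(x)$. Therefore \eqref{almost} implies
\begin{equation}\label{far}
\dist(x,\cK)\ge\max\Big(\frac{\rho}{6\Lambda},\frac{|x|}{6\Lambda^2}\Big).
\end{equation}

\medskip\noindent
Step 3 (\emph{an exterior ball}). Let $k_0=\lceil\delta^{-1}\log(6\Lambda)\rceil$. For $0\le k\le k_0+1$, set $l_k=\delta^{-4k}/R$ and
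\[
\Sigma_k=\big\{(t,x,z):\ |t|\le kR^{1/2},\ |x|\le\tfrac12,\ |Sz|^2\le l_k,\ w(t,x,z)\ge-l_k\big\}.
\]
These compact sets increase with $k$ and contain the origin. Their points satisfy \eqref{almost}, because $l_k\le\Lambda^C/R$. Hence the numbers $r_k=\min_{\Sigma_k}\dist(x,\cK)$ are nonincreasing and lie in $[\rho/(6\Lambda),\rho]$. By the choice of $k_0$, there is $k\le k_0$ with
\[
r_{k+1}\ge(1-\delta)r_k .
\]

Let $(\bar t,\bar x,\bar z)\in\Sigma_k$ realize $r:=r_k$, let $x_0\in\cK$ be nearest to $\bar x$, and define
\[
n=S^{-1}(\bar x-x_0)/r,\qquad \sigma=\sqrt{l_k}/\delta .
\]
Then $|n|=1$ and $R^{-1/2}\le\sigma\le\Lambda^CR^{-1/2}$. Also $|\bar x|\le\frac14$ by \eqref{far}. The set $\cK$ contains $x_0+S\xi$ whenever $\xi_1\ge2|G\xi'|$. Since $x_0$ is the nearest point, $n\cdot\xi\le0$ for all such $\xi$. Taking $\xi_1=1$ gives
\begin{equation}\label{normal}
|G^{-1}n'|\le-2n_1\le2 .
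\end{equation}

We now rescale. For $|\tau|,|\xi|\le1$ and $|\zeta|\le1/\delta$, set
\[
W(\tau,\xi,\zeta)=\sigma^{-2}\,w\big(\bar t+r\tau/\sigma,\ \bar x+rS\xi,\ \sigma S^{-1}\zeta\big),\qquad a(\zeta)=|\zeta'|^2-\zeta_1^2 .
\]
This function has four properties.
\begin{itemize}
\item[(a)] $W\le a(\zeta)+\delta$, by \eqref{saddle}.
\item[(b)] $W(0,0,\bar\zeta)\ge-\delta^2$ for some $|\bar\zeta|\le\delta$, since $(\bar t,\bar x,\bar z)\in\Sigma_k$.
\item[(c)] If $W(\tau,\xi,\zeta)\ge-\delta^{-2}$, then $|n+\xi|\ge1-\delta$. Indeed, the corresponding point $(t,x,z)$ lies in $\Sigma_{k+1}$, so $\|x-x_0\|\ge(1-\delta)r$.
\item[(d)] At an interior local maximum of $W-\phi(\zeta)-\psi(\tau,\xi)$,
\[
D^2\phi[D\psi]+\cD^2\psi[b]+\frac{\vep}{\sigma^2}\,{\rm tr}(S^{-2}D^2\psi)\ge0,\qquad b:=\Big(1,\ D\phi-\frac\sigma rS^{-2}D\psi\Big).
\]
This is \eqref{twop} in the new variables, divided by $\sigma^4/r^2$.
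\end{itemize}
Since positions are scaled by $S$ and shifts by $S^{-1}$, the matrix $G$ appears in (d) only in small terms:
\begin{equation}\label{errors}
\frac\sigma r|S^{-2}|\le\Lambda^CR^{-1/2},\qquad\frac{\vep}{\sigma^2}|S^{-2}|\le\Lambda^CR^{-3}.
\end{equation}

\medskip\noindent
Step 4 (\emph{the barrier}). We choose $\phi$ according to the direction of $n$. In both cases we write $\zeta=yn+\eta$, with $y$ linear in $\zeta$.

If $|n'|\le\frac12$, which is always so when $d=1$, take $y=\zeta\cdot n$ and
\begin{equation}\label{phi1}
\phi=y+6|\eta|^2 .
\end{equation}
Here $a(n)\le-\frac12$, so $a(\zeta)\le-\frac14y^2+5|\eta|^2$.

If $|n'|>\frac12$, take $y=\zeta'\cdot n'/|n'|^2$, so that $\eta'\perp n'$, and
\begin{equation}\label{phi2}
\phi=2|\eta'|^2-\tfrac12\eta_1^2+F(y),\qquad F(y)=\theta y^2+(|y|-1)_+^3 .
\end{equation}
Here $a(\zeta)\le|\eta'|^2-\frac34\eta_1^2+4y^2$.

In this step, $C_*$ denotes constants independent of $n,\beta,\delta$. In both cases $\phi(0)=0$, the $C^2$ norm of $\phi$ on bounded sets is bounded independently of $n$, and
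\begin{equation}\label{coerc}
\phi(\zeta)\ge a(\zeta)+\tfrac18|\zeta|^2-C_* .
\end{equation}

For $0<\beta\le\frac12$, let
\[
s=2\delta+n\cdot\xi+|\xi|^2+\tau^2,\qquad\psi=\beta\log\frac{s}{2\delta}.
\]
Let $(\tau_*,\xi_*,\zeta_*)$ maximize $W-\phi-\psi$ over the part of the domain of $W$ where $s\ge\delta/2$. On this set $\psi\ge-1$. By (b), the maximum is at least $-1$ if $\delta$ is small. Thus (a) and \eqref{coerc} give, at the maximum point,
\[
|\zeta_*|\le C_*,\qquad W\ge-C_*,\qquad\psi\le C_* .
\]
For small $\delta$, property (c) applies and gives $2n\cdot\xi_*+|\xi_*|^2\ge-2\delta$. Hence
\begin{equation}\label{ssmall}
\delta+\tfrac12|\xi_*|^2+\tau_*^2\le s\le2\delta e^{C_*/\beta}.
\end{equation}
If $\delta$ is small in terms of $\beta$, the maximum point is therefore interior.

We have $\cD\psi=(\beta/s)\cD s$ and $\cD^2\psi[b]=-\beta s^{-2}(\cD s\cdot b)^2+2\beta s^{-1}|b|^2$. Multiplying (d) by $s^2/\beta$ and using \eqref{errors}, we find
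\[
(\cD s\cdot b)^2\le\beta D^2\phi[Ds]+2s|b|^2+\Lambda^CR^{-3},\qquad|b-(1,D\phi)|\le\Lambda^CR^{-1/2}.
\]
By \eqref{ssmall}, $|\cD s-(0,n)|\le C_*\sqrt s$. It follows that
\[
|n\cdot D\phi(\zeta_*)|\le C_*(\sqrt\beta+\sqrt s)+\Lambda^CR^{-1/2}.
\]
We choose first $\beta$, then $\delta$, and then $M$, to obtain
\begin{equation}\label{flat}
|n\cdot D\phi(\zeta_*)|\le\theta .
\end{equation}

For \eqref{phi1} we have $n\cdot D\phi\equiv1$, so that case cannot occur. Hence $d\ge2$, $|n'|>\frac12$, and $\phi$ is given by \eqref{phi2}. Now $n\cdot D\phi=F'(y)$, and \eqref{flat} gives $|y(\zeta_*)|\le\frac12$.

\medskip\noindent
Step 5 (\emph{the new saddle}). For $|\zeta|\le\frac14$ we have $|y(\zeta_*+\zeta)|\le1$. Therefore
\[
\phi(\zeta_*+\zeta)=\phi(\zeta_*)+D\phi(\zeta_*)\cdot\zeta+q(\zeta),\qquad q(\zeta):=2|\eta'|^2+\theta y^2-\tfrac12\eta_1^2 .
\]
Also, $\psi$ is $C$-Lipschitz within distance $\delta/10$ of $(\tau_*,\xi_*)$. Let $(t^*,x^*,z^*)$ be the maximum point in the original variables, and let $p=\sigma SD\phi(\zeta_*)$, so that $|p|\le\Lambda^C\sigma$. Maximality gives
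\begin{equation}\label{newineq}
w(t^*+t,x^*+x,z^*+z)-w(t^*,x^*,z^*)-p\cdot z\le q(Sz)+\Lambda^C\sigma^2\big(\sigma|t|+|x|\big)
\end{equation}
whenever $|Sz|\le\sigma/4$ and $\sigma|t|+|x|\le\Lambda^{-C}$.

Apply \eqref{inv} to $u_1$ at $(t^*,x^*+z^*)$ and to $u_2$ at $(t^*,x^*)$, with time factor $2$ and space factor $\lambda=\sigma/(4\Lambda^{1/2})$. In each case take $\ell=p\cdot x+{\rm const}$, with the constant chosen so that the new function vanishes at the origin. By \eqref{newineq}, the new pair satisfies $\hat w(0,0,0)=0$ and, for $|t|\le\hat R:=R^{1/12}$ and $|x|,|z|\le1$,
\[
\hat w(t,x,z)\le2q(Sz)+\Lambda^C\sigma\hat R\le2q(Sz)+\Lambda^CR^{-5/12}\le2q(Sz)+\hat R^{-4}.
\]

\medskip\noindent
Step 6 (\emph{the determinant}). Let $\nu=n'/|n'|$. The quadratic form $z\mapsto2q(Sz)$ equals $-1$ at $e_1$. It is bounded above by $G_1[z']$, where
\[
G_1=G^{1/2}\big(4({\rm Id}-\nu\otimes\nu)+8\theta\,\nu\otimes\nu\big)G^{1/2}.
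\]
By the min-max principle, its lowest eigenvalue is at most $-1$, and the others are bounded, in order, by those of $G_1$. After a rotation we thus have a $(\hat G,\hat R)$-saddle, where $\hat G$ is diagonal with the eigenvalues of $G_1+\theta\,{\rm Id}$. Finally,
\[
\det\hat G=\det G\cdot\det N,\qquad N=4({\rm Id}-\nu\otimes\nu)+8\theta\,\nu\otimes\nu+\theta G^{-1}.
\]
By \eqref{normal}, $G^{-1}[\nu]\le4$, so $N[\nu]\le12\theta$. For unit vectors $e\perp\nu$ we have $N[e]\le5$. Hadamard's inequality gives $\det N\le12\theta\,5^{d-2}\le12^{-4d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nosaddle}]
Set $\Lambda=(\Lambda_0/\theta)^d$, and apply Proposition \ref{step} as many times as possible. After $j$ applications we have a $(G_j,R^{12^{-j}})$-saddle with
\[
G_j\ge\theta\,{\rm Id},\qquad\det G_j\le12^{-4dj}\Lambda_0^{d-1}.
\]
These inequalities imply $G_j\le\Lambda\,{\rm Id}$ and $12^j\le(\Lambda_0/\theta)^{1/4}$. So the process stops, and it can only stop because $R^{12^{-j}}<\Lambda^M$. Hence $\log R\le M(\Lambda_0/\theta)^{1/4}\log\Lambda\le C\Lambda_0^{1/3}$.
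\end{proof}

\section{Gradient estimates}\label{S4}

In this section, up to the proof of Theorem \ref{T3}, $u$ is a smooth solution of \eqref{E} in $Q_1$ with $0<\vep\le1$ and $|u|\le1$.

\begin{proposition}\label{space}
We have $|Du|\le C$ in $Q_{1/2}$.
\end{proposition}

\begin{proof}
For $0<r\le r_0:=e^{-3}$, let $\omega(r)=r-r/|\log r|$. Then
\[
\tfrac12\le\omega'\le1,\qquad\omega''(r)\le-\frac1{r\log^2r}.
\]
Let $\chi(t,x)=\big(\frac34-\max(|t|,|x|)\big)_+$ and
\[
L=\sup\Big\{\chi(t,x)^2\,\frac{u(t,x+z)-u(t,x)}{\omega(|z|)}:\ (t,x)\in\overline Q_{3/4},\ 0<|z|\le r_0\Big\}.
\]
It is enough to bound $L$, and we may assume $\max\chi^2|Du|>0$. Since $u\in C^2$ and $1/|\log r|\gg r$ for small $r$, we have $L>\max\chi^2|Du|$. Hence the supremum is attained at some $(t_0,x_0,z_0)$ with $z_0\ne0$. Rotate so that $z_0=re_1$, and write $\chi_0=\chi(t_0,x_0)$.

Suppose that $L$ is large. From $L\omega(r)\le2\chi_0^2$ we get $r\le4\chi_0^2/L$. So $r$ is small and $\chi_0\ge\sqrt r$. Set
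\[
K=L/\chi_0^2\ge1,\qquad\Lambda_0=4\log^2r,\qquad p=K\omega'(r)e_1 .
\]
For $|z|\le r/2$ we have $|z_0+z|\le r+z_1+|z'|^2/r$, and Taylor's formula gives
\[
K\omega(|z_0+z|)\le K\omega(r)+p\cdot z+\frac{K}{\Lambda_0r}\big(\Lambda_0|z'|^2-z_1^2\big).
\]
If $|t-t_0|,|x-x_0|\le\kappa\le\chi_0/2$, then $L/\chi(t,x)^2\le K(1+6\kappa/\chi_0)$. Therefore
\[
u(t,x+z_0+z)-u(t,x)-K\omega(r)-p\cdot z\le\frac{K}{\Lambda_0r}\big(\Lambda_0|z'|^2-z_1^2\big)+\frac{9Kr\kappa}{\chi_0},
\]
and the left side vanishes at $(t,x,z)=(t_0,x_0,0)$.

Apply \eqref{inv} at $(t_0,x_0+z_0)$ and at $(t_0,x_0)$, with $\lambda=r/2$, $\tau=\Lambda_0r/K$ and $\ell=p\cdot x+{\rm const}$. Let $R=r^{-1/12}$. For rescaled variables $|t|\le R$ and $|x|\le2$, we can take $\kappa=2\Lambda_0rR$, which is less than $\chi_0/2$. The rescaled error term is
\[
36\Lambda_0\kappa/\chi_0\le72\Lambda_0^2\,r^{5/12}\le R^{-4}.
\]
We have obtained a $(\Lambda_0\,{\rm Id},R)$-saddle. Theorem \ref{nosaddle} gives $|\log r|\le C|\log r|^{2/3}$, which is false for small $r$.
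\end{proof}

Once $Du$ is bounded, the time derivative yields to a Bernstein argument with the auxiliary function $u^2$, as in \cite{L,P}.

\begin{proposition}\label{time}
We have $|\cD u|\le C_1$ in $Q_{1/4}$, with $C_1=C_1(d)$.
\end{proposition}

\begin{proof}
Let $b=(1,Du)$ and $Y=Du_t+D^2u\,Du$. Define
\[
\cL f=\cD^2f[b]+\vep\Delta f+2Y\cdot Df,\qquad\Gamma(f,g)=(b\cdot\cD f)(b\cdot\cD g)+\vep Df\cdot Dg,
\]
and write $\Gamma(f)=\Gamma(f,f)$. Then $\cL(fg)=f\cL g+g\cL f+2\Gamma(f,g)$. Differentiating \eqref{E} gives $\cL u_t=\cL u_{x_k}=0$, and \eqref{E} itself gives $\cL u=2Y\cdot Du$.

Set $E^2=|Y|^2+\vep|D^2u|^2$ and $J=u^2+\mu|Du|^2$, with $\mu\ge1$. In $Q_{1/2}$, with constants independent of $\mu$,
\[
\cL J\ge2\Gamma(u)+2\mu E^2-CE,\qquad\Gamma(J)^{1/2}\le2\Gamma(u)^{1/2}+C\mu E .
\]
Let $q=\pm u_t$, and let $\eta\in C_c^\infty(Q_{1/2})$ satisfy $0\le\eta\le1$, with $\eta=1$ on $Q_{1/4}$. It suffices to bound $\eta^2q$ from above at a maximum point of $\eta^2q+J$. We may assume that $\eta>0$ and $q\ge2|Du|^2$ there, so that
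\[
\Gamma(u)\ge(u_t+|Du|^2)^2\ge q^2/4 .
\]
The first order condition gives $2\Gamma(\eta^2,q)=-8q\Gamma(\eta)-4\Gamma(\eta,J)/\eta$. Since $\cL\eta^2\ge-C(1+E)$, the second order condition gives
\[
0\ge2\Gamma(u)+2\mu E^2-C(1+q)(1+E)-\frac C\eta\big(\Gamma(u)^{1/2}+\mu E\big).
\]
We use $CqE\le q^2/8+2C^2E^2$ and fix $\mu=2C^2+1$. Young's inequality then yields $q^2\le C'(1+q+\eta^{-2})$, so $\eta^2q$ is bounded.
\end{proof}

We pass from the Lipschitz bound to the H\"older estimate with the scaling of \cite{EvSa}.

\begin{lemma}\label{improve}
There are $\vep_0,\rho_0\in(0,\frac14]$ with the following property. If $\vep\le\vep_0$, there exist $\rho\in[\rho_0,\frac14]$ and an affine function $\ell$ with $|\cD\ell|\le C_1$ such that, with $p=D\ell$, the function
\[
\tilde u(t,x)=\frac4\rho\,(u-\ell)\big(\rho t,\ \rho tp+\tfrac\rho2x\big)
\]
is defined in $Q_1$ and satisfies $|\tilde u|\le1$. It solves \eqref{E} with parameter $4\vep$.
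\end{lemma}

\begin{proof}
Otherwise there are solutions $u_j$, with $\vep_j\to0$, for which no $\rho\in[1/j,\frac14]$ works. By Proposition \ref{time}, a subsequence converges uniformly in $Q_{1/4}$ to a $C_1$-Lipschitz viscosity solution $u$ of \eqref{E} with $\vep=0$. Lemma \ref{blow} provides $\rho>0$ and $\ell$, with $|\cD\ell|\le C_1$, such that $|u-\ell|\le\rho/8$ in $Q_{(C_1+1)\rho}\subset Q_{1/4}$. This $\rho$ and this $\ell$ work for $u_j$ when $j$ is large, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We may assume $K\ge1$. Using \eqref{inv} with $\ell=0$, $\lambda$ small and $\tau=\lambda^2/K$, we reduce to the setting of this section. It is then enough to prove that $|\cD u(X)-\cD u(0)|\le C|X|^\alpha$ for $X=(t,x)$ near the origin.

Let $j_*\ge0$ be the first index with $4^{j_*}\vep>\vep_0$. Iterating Lemma \ref{improve} gives solutions $u_0=u,u_1,\dots,u_{j_*}$, bounded by $1$ in $Q_1$, with parameters $4^j\vep\le1$. Each $u_j$ is obtained from $u$ by \eqref{inv}, with
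\[
\lambda_j=2^{-j}\tau_j\ge\kappa^j,\qquad\kappa:=\rho_0/2,\qquad|p_j|\le2C_1 .
\]
At corresponding points,
\[
Du_j=2^j(Du-p_j),\qquad\partial_tu_j=4^j(u_t+p_j\cdot Du)+{\rm const}.
\]
Thus $X$ corresponds to a point $X_j$ with $|X_j|\le C_2\kappa^{-j}|X|$, and
\begin{equation}\label{osc}
|\cD u(X)-\cD u(0)|\le C2^{-j}\,|\cD u_j(X_j)-\cD u_j(0)| .
\end{equation}

By Proposition \ref{time}, $|\cD u_j|\le C_1$ in $Q_{1/4}$. Since $4^{j_*}\vep>\vep_0$, the equation of $u_{j_*}$ is uniformly elliptic there, with constants depending only on $d$. The interior gradient H\"older estimate for quasilinear equations \cite[Theorem 13.6]{GT} bounds $\cD u_{j_*}$ in $C^{0,\alpha_0}(Q_{1/8})$, with $\alpha_0$ and the bound depending only on $d$.

Choose $\alpha\le\alpha_0$ with $\kappa^\alpha\ge\frac12$. Given $X$ with $C_2|X|<\frac18$, take the largest $j\le j_*$ such that $C_2\kappa^{-j}|X|<\frac18$. If $j<j_*$, the right side of \eqref{osc} is at most $C\kappa^{\alpha j}\le C|X|^\alpha$. If $j=j_*$, it is at most $C2^{-j}(\kappa^{-j}|X|)^\alpha\le C|X|^\alpha$.
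\end{proof}

\section{The transport problem with arbitrary marginals}\label{S5}

To apply Theorem \ref{T3} we only need a bound on $u$. Write $e(\vep)=\vep(1+|\log\vep|)$, and recall that $\int m\log m\ge0$ for probability densities on $\T^d$.

\begin{lemma}\label{apriori}
Let $(u,m)$ be given by Theorem \ref{exist}, with $\vep\le1$ and $\int u(\frac12,x)\,dx=0$. Then
\begin{gather}
u(t,y)-u(s,x)\le\frac{\dd(x,y)^2}{2(t-s)}+Ce(\vep)\qquad\text{for }0\le s<t\le1,\label{HL}\\
-\frac C{1-t}\le u(t,x)\le\frac Ct .\label{supb}
\end{gather}
\end{lemma}

\begin{proof}
Let $\gamma:[s,t]\to\T^d$ be a minimizing geodesic from $x$ to $y$. Let $Z$ be uniformly distributed in $[-\frac12,\frac12]^d$, and set
\begin{equation}\label{path}
X_r=\gamma(r)+\lambda(r)Z,\qquad\lambda(r)=\sqrt\vep\,\min(r-s,t-r).
\end{equation}
The law of $X_r$ has density at most $\lambda(r)^{-d}$. Since $\int m(r)=1$, Jensen's inequality gives $\mathbb E\log m(r,X_r)\le d\,|\log\lambda(r)|$. By \eqref{sys},
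\[
\frac{d}{dr}u(r,X_r)\le\frac12|\dot X_r|^2+\vep\log m(r,X_r),\qquad\mathbb E|\dot X_r|^2=|\dot\gamma|^2+\frac{d\vep}{12}.
\]
Taking expectations and integrating gives \eqref{HL}.

Next, \eqref{sys} implies
\begin{equation}\label{energy}
\int u(t)m(t)-\int u(s)m(s)=\int_s^t\!\!\int\Big(\frac{|Du|^2}2+\vep\log m\Big)m\ \ge\ \int_s^t\!\!\int\frac{|Du|^2}2\,m .
\end{equation}
Normalize for a moment by $\int u(0)m_0=0$, so that $\int u(1)m_1\ge0$. Integrating \eqref{HL} against $m_0$ when $s=0$, and against $m_1$ when $t=1$, gives \eqref{supb}. In particular $u(\frac12,\cdot)$ is bounded, so the two normalizations differ by a bounded constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
First we bound the infimum in \eqref{func}. Take \eqref{path} with $s=0$, $t=1$, and with $\gamma$ a random geodesic, independent of $Z$, whose endpoints have the law of an optimal plan. The law of $X_r$, with velocity $\mathbb E[\dot X_r\,|\,X_r]$, is admissible, and it gives
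\begin{equation}\label{cost}
\inf\cB_\vep\le\tfrac12W_2^2(m_0,m_1)+Ce(\vep).
\end{equation}

Let $m_0^n,m_1^n$ be the convolutions of $m_0,m_1$ with the heat kernel at time $1/n$. Let $(u^n,m^n)$ be the corresponding normalized solutions. Convolving $(m,mv)$ in space does not increase $\cB_\vep$, by Jensen's inequality. Hence $\cB_\vep(m^n,Du^n)$ is at most the infimum in \eqref{func}.

By \eqref{supb} and Theorem \ref{T3}, the functions $u^n$ and $\vep\log m^n=u^n_t+\frac12|Du^n|^2$ satisfy \eqref{mainest}. For fixed $\vep$, Schauder estimates then bound all their derivatives locally in $Q$. A subsequence converges to a smooth solution $(u^\vep,m^\vep)$ of \eqref{sys}, which satisfies \eqref{mainest}, and also \eqref{HL}, \eqref{supb} and \eqref{energy} for times in $(0,1)$.

The bound on the kinetic energy gives $W_2(m^n(s),m^n(t))\le C|t-s|^{1/2}$, so $m^\vep$ joins $m_0$ to $m_1$. By Fatou's lemma, $(m^\vep,Du^\vep)$ is a minimizer. The functional is convex in $(m,mv)$. The entropy is strictly convex in $m$, and for fixed $m>0$ the kinetic energy is strictly convex in $v$. Hence the minimizer is unique. By \eqref{sys} it determines $\cD u^\vep$, and therefore the normalized $u^\vep$.
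\end{proof}

\section{The vanishing entropy limit}\label{S6}

\subsection{Convergence and selection}

We begin with the behavior outside the supports.

\begin{lemma}\label{infinite}
Let $x_0\notin\supp m_0$ and $H>0$. There is $t_1>0$, independent of $\vep\in(0,1]$, such that
\[
u^\vep(t,x_0)\ge H(1-t/t_1)^2-C_3\qquad\text{for }0<t\le t_1,
\]
where $C_3=C_3(d)$.
\end{lemma}

\begin{proof}
Take $r<\frac12$ such that $\overline B_r(x_0)$ does not meet $\supp m_0$. By \eqref{supb}, the approximations $u^n$ satisfy $u^n\ge-C_3$ for $t\le\frac12$. On $[0,t_1]\times\overline B_r(x_0)$ consider
\[
\phi=H(1-t/t_1)^2-H|x-x_0|^2/r^2-C_3 .
\]
If $t_1\le\frac12$ is small in terms of $H,r,d$, then $\cD^2\phi[(1,D\phi)]+\vep\Delta\phi>0$. So $u^n-\phi$ has no interior minimum. It is nonnegative on the lateral boundary and at $t=t_1$. At a minimum on $t=0$ we would have
\[
\vep\log m_0^n\ge u^n_t\ge-2H/t_1 .
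\]
This is false for large $n$, because $m_0^n\to0$ uniformly in $\overline B_r(x_0)$. Thus $u^n\ge\phi$, and we let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Step 1 (\emph{the equation}). Compactness follows from \eqref{mainest}. Any limit $u$ is a viscosity solution by stability, and $\vep\log m^\vep\to-I$ locally uniformly by \eqref{sys}. Since $m^\vep(t)$ has unit mass, $I\ge0$. This proves (i), and shows that $u_t\le0$. From \eqref{HL},
\begin{equation}\label{HL0}
u(t,y)-u(s,x)\le\frac{\dd(x,y)^2}{2(t-s)}\qquad\text{for }0<s<t<1 .
\end{equation}

\medskip\noindent
Step 2 (\emph{the boundary values}). Set $\varphi_0=u(0^+,\cdot)$ and $\varphi_1=u(1^-,\cdot)$. The first is lower semicontinuous and bounded below, and the second is upper semicontinuous and bounded above. Inequality \eqref{HL0} extends to $s=0$ and $t=1$. Lemma \ref{infinite} and time reversal give the infinite values outside the supports.

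Along a further subsequence, $m^\vep\to\mu$ in $C([0,1];\cP(\T^d))$. Write $W=W_2(m_0,m_1)$. The kinetic energy on $[s,t]$ is at least $W_2^2(m^\vep(s),m^\vep(t))/(2(t-s))$. Hence \eqref{cost} shows that $\mu$ is a constant speed geodesic, and \eqref{energy} gives
\[
\int u(1-s)\,d\mu_{1-s}-\int u(s)\,d\mu_s\ge(1-2s)\frac{W^2}2 .
\]
Integrating \eqref{HL0} against optimal plans, we also have
\[
\int u(2s)\,dm_0-\int u(s)\,d\mu_s\le\frac{sW^2}2,\qquad\int u(1-s)\,d\mu_{1-s}-\int u(1-2s)\,dm_1\le\frac{sW^2}2 .
\]
Combining these and letting $s\to0$, monotone convergence yields
\[
\int\varphi_1\,dm_1-\int\varphi_0\,dm_0\ge\frac{W^2}2 .
\]
So the nonpositive function $\varphi_1(y)-\varphi_0(x)-\frac12\dd(x,y)^2$ vanishes almost everywhere for every optimal plan. Being upper semicontinuous, it vanishes on the support of the plan. These supports project onto $\supp m_0$ and $\supp m_1$, so $\varphi_0,\varphi_1$ are finite there. This proves (ii).

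Along a transport ray, \eqref{HL0} is an equality between times $0$ and $1$, and hence between any two times. Differentiating, we get $u_t+Du\cdot\dot\gamma=\frac12|\dot\gamma|^2$, that is, $I+\frac12|Du-\dot\gamma|^2=0$. This proves (iii).

\medskip\noindent
Step 3 (\emph{uniqueness}). Assume that the Kantorovich pair is unique up to a constant. Let $u_1,u_2$ be continuous viscosity solutions satisfying (ii). After adding a constant, they have the same limits $\varphi_0,\varphi_1$ on all of $\T^d$. For $s\in(0,1)$ consider
\[
F(t,x)=u_1(t+s,x)-u_2(t,x),\qquad0<t<1-s .
\]
By monotonicity in time, the upper limit of $F$ at $(0,x)$ is at most $u_1(s,x)-\varphi_0(x)\le0$. Its upper limit at $(1-s,x)$ is at most $\varphi_1(x)-u_2(1-s,x)\le0$.

Suppose $\sup F>0$. For small $\kappa>0$, the function $F+\kappa t^2$ then attains its maximum on a compact subset of the open cylinder. The function $U=u_1(\cdot+s,\cdot)+\kappa t^2$ satisfies $\cD^2U[(1,DU)]\ge2\kappa$ in the viscosity sense. Doubling the variables with a quadratic penalty \cite[Theorem 3.2]{CIL} gives a common spatial gradient $p$ and matrices $M_1\le M_2$ with
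\[
2\kappa\le M_1[(1,p)]\le M_2[(1,p)]\le0,
\]
which is absurd. Thus $F\le0$. Letting $s\to0$ and exchanging the roles gives $u_1=u_2$. All subsequential limits therefore coincide.

Finally, we recall why rectifiable connectedness, say of $\supp m_0$, implies uniqueness of the pair. Given $x\in\supp m_0$, choose $y$ with $(x,y)$ in the support of an optimal plan, and lift both points to $\R^d$ so that $|x-y|=\dd(x,y)$. Every Kantorovich pair satisfies
\[
\varphi_0(\tilde x)\ge\varphi_0(x)+\tfrac12|x-y|^2-\tfrac12|\tilde x-y|^2\qquad\text{for }\tilde x\in\supp m_0 .
\]
So all the functions $\varphi_0$ are Lipschitz and have a common subgradient at each point. Along a Lipschitz path in $\supp m_0$ their derivatives agree almost everywhere. Hence they differ by constants, and $\varphi_0$ determines $\varphi_1$.
\end{proof}

\subsection{Further comments}

\paragraph{The exponent.} In Theorem \ref{T3} one cannot take $\alpha>\frac13$. Indeed, define $g$ by $g(0)=0$ and $\frac13(g')^3+\vep g'=-x_1$. Then $u=\frac12t^2+g(x_1)$ is a smooth solution of \eqref{E}, and $g'\to-(3x_1)^{1/3}$ as $\vep\to0$. Our argument does not identify the best exponent.

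\paragraph{What remains open.} By (iii), the velocities $Du^\vep$ converge along transport rays for the whole family, whatever the marginals. When the Kantorovich pair is not unique, we do not know whether the whole family $u^\vep$ converges. Theorem \ref{T3} is local, so it also applies in the interior of the domains considered in \cite{P}. We have not treated estimates up to a Neumann boundary, potentials, or nonquadratic Hamiltonians.

\appendix
\section{Appendix: blow-ups of the limit equation}

The following proof is the argument of \cite{CEG,CE} for infinity harmonic functions, with cones replaced by the function $|x|^2/2t$. The corresponding monotone slopes appear in \cite{EvSa,O}.

\begin{lemma}\label{blow}
Let $u$ be a Lipschitz viscosity solution of $\cD^2u[(1,Du)]=0$ near $0\in\R^{1+d}$. As $\rho\to0$, every locally uniform subsequential limit of $(u(\rho\,\cdot)-u(0))/\rho$ is linear.
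\end{lemma}

\begin{proof}
Extend $u$ to an $L$-Lipschitz function on $\R^{1+d}$, and define
\[
h^\pm_\tau(X)=\frac1\tau\max_y\Big\{\pm\big(u(X\pm(\tau,y))-u(X)\big)-\frac{|y|^2}{2\tau}\Big\}.
\]
Maximizers satisfy $|y|\le2L\tau$, so these quantities are bounded, and they are continuous in $X$.

For $X$ near $0$ and $\tau$ small, they are nondecreasing in $\tau$. To see this for $h^+$, let $\kappa>0$ and
\[
\phi(s,y)=\frac{|y|^2}{2s}+s\,h^+_\tau(X)+\kappa s(\tau-s).
\]
The function $u(X+(s,y))-u(X)-\phi(s,y)$ is nonpositive at $s=\tau$, is at most $Cs$, and tends to $-\infty$ as $|y|\to\infty$. It has no interior maximum, because $\cD^2\phi[(1,D\phi)]=-2\kappa<0$. So it is nonpositive for $0<s\le\tau$. Letting $\kappa\to0$ gives $h^+_s(X)\le h^+_\tau(X)$. The case of $h^-$ follows by time reversal.

Let $k^\pm=\lim_{\tau\to0}h^\pm_\tau(0)$. If $X_s=(s,y_s)$ realizes $h^+_s(0)$, then
\[
h^+_s(0)\le h^-_s(X_s)\le h^-_\tau(X_s)\qquad\text{for }s<\tau .
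\]
Hence $k^+\le k^-$, and by symmetry $k^+=k^-=:k$.

Let $U+kt$ be a blow-up limit. Then $U$ is an entire Lipschitz solution, $U(0)=0$, and its slopes satisfy $h^\pm_\tau(0)=0$ for every $\tau$. In particular $U(t,x)\le|x|^2/2t$ for $t>0$. This gives $h^+_T(X)\le C(X)/T$ for large $T$. By monotonicity, $h^+_\tau(X)\le0$ for all $\tau$ and $X$, that is,
\begin{equation}\label{sub}
U(t,y)-U(s,x)\le\frac{|y-x|^2}{2(t-s)}\qquad\text{for }s<t .
\end{equation}

For $t,s>0$, choose $p_t,q_s$ with $U(t,tp_t)=t|p_t|^2/2$ and $U(-s,-sq_s)=-s|q_s|^2/2$. Applied to these two points, \eqref{sub} forces $p_t=q_s$. So there is $p$ with $U(T,Tp)=T|p|^2/2$ for all $T\in\R$. Apply \eqref{sub} to $(t,x)$ and $(T,Tp)$, and let $T\to\pm\infty$. We obtain $U(t,x)=p\cdot x-t|p|^2/2$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BaBu} G. Barles, J. Busca, Existence and comparison results for fully nonlinear degenerate elliptic equations without zeroth-order term, Comm. Partial Differential Equations 26 (2001).
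\bibitem{BB} J.-D. Benamou, Y. Brenier, A computational fluid mechanics solution to the Monge--Kantorovich mass transfer problem, Numer. Math. 84 (2000).
\bibitem{BGN} E. Bernton, P. Ghosal, M. Nutz, Entropic optimal transport: geometry and large deviations, Duke Math. J. 171 (2022).
\bibitem{BP} G. Bocchi, A. Porretta, Entropy-minimizing dynamical transport on Riemannian manifolds, arXiv:2401.01953.
\bibitem{Bo} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es, Ann. Inst. Fourier 19 (1969).
\bibitem{CMP} P. Cardaliaguet, S. Munoz, A. Porretta, Free boundary regularity and support propagation in mean field games and optimal transport, arXiv:2308.00314.
\bibitem{CE} M. G. Crandall, L. C. Evans, A remark on infinity harmonic functions, Electron. J. Differ. Equ. Conf. 6 (2001).
\bibitem{CEG} M. G. Crandall, L. C. Evans, R. F. Gariepy, Optimal Lipschitz extensions and the infinity Laplacian, Calc. Var. Partial Differential Equations 13 (2001).
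\bibitem{CIL} M. G. Crandall, H. Ishii, P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, Bull. Amer. Math. Soc. 27 (1992).
\bibitem{EvSa} L. C. Evans, O. Savin, $C^{1,\alpha}$ regularity for infinity harmonic functions in two dimensions, Calc. Var. Partial Differential Equations 32 (2008).
\bibitem{EvSm} L. C. Evans, C. K. Smart, Everywhere differentiability of infinity harmonic functions, Calc. Var. Partial Differential Equations 42 (2011).
\bibitem{GT} D. Gilbarg, N. S. Trudinger, Elliptic Partial Differential Equations of Second Order, Springer, 2001.
\bibitem{IL} H. Ishii, P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, J. Differential Equations 83 (1990).
\bibitem{L} P.-L. Lions, Lectures on mean field games, Coll\`ege de France, 27 November and 4 December 2009.
\bibitem{MWZ} D. Ma, P. Wang, H. Zhu, The $C^{p'}$-regularity conjecture at large exponents, arXiv:2612.05326.
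\bibitem{Mu} S. Munoz, Classical and weak solutions to local first-order mean field games through elliptic regularity, Ann. Inst. H. Poincar\'e C 39 (2022).
\bibitem{NW} M. Nutz, J. Wiesel, Entropic optimal transport: convergence of potentials, Probab. Theory Related Fields 184 (2022).
\bibitem{O} OpenAI, Uniform interior $C^{1,\alpha}$ estimates for infinity-harmonic functions, preprint, 4 October 2026, github.com/openai/math.
\bibitem{P} A. Porretta, Regularizing effects of the entropy functional in optimal transport and planning problems, arXiv:2203.04856.
\bibitem{Sa} O. Savin, $C^1$ regularity for infinity harmonic functions in two dimensions, Arch. Ration. Mech. Anal. 176 (2005).
\bibitem{X} K. Xu, Infinity-harmonic functions and inverse mean curvature flow clusters, arXiv:2607.06698.
\end{thebibliography}

\end{document}
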